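\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\e}{\varepsilon}
\newcommand{\sm}{\smallsetminus}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{On the rigidity of conformal foliations and flows}
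\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A foliation is conformal if its holonomy preserves a transverse conformal structure. We prove the foliated Ferrand--Obata conjecture: a smooth conformal foliation of codimension at least $3$ on a compact manifold is Riemannian or transversely M\"obius. We then classify the non-Riemannian conformal flows on compact manifolds of dimension at least $4$. They are the suspensions of non-elliptic M\"obius transformations and the linear flows on Hopf manifolds. Both results hold for every regular transverse parabolic geometry of rank one, in particular for strictly pseudoconvex CR structures. No analyticity or completeness is assumed.
\end{abstract}

\maketitle

\section{Introduction}

A closed Weyl connection is locally the Levi-Civita connection of a metric defined up to a constant factor. Belgun and Moroianu \cite{BM} asked whether such a connection on a compact manifold can be reducible without being flat or globally metric, and excluded this for tame connections. Examples do exist \cite{MN}. Their structure was found by Kourganoff \cite{Ko} (see also \cite{FZ}) from a fact about foliations: if the holonomy of a foliation of a compact manifold acts by similarities, then either it preserves a metric or the transverse structure is flat. The natural setting for this alternative is the following.

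\begin{definition}
A foliation of codimension $q$ is \emph{conformal} if its holonomy pseudogroup preserves a given conformal structure on a complete transversal. It is \emph{transversely M\"obius} if this structure is locally that of the round sphere $S^q$, and \emph{Riemannian} if the pseudogroup preserves some Riemannian metric. A \emph{flow} is an oriented foliation of dimension $1$.
\end{definition}

All objects are smooth, and foliated manifolds are connected and without boundary. If a conformal foliation is Riemannian, the invariant metric can be taken in the conformal class: choose the one with the same volume density. There are two simple families of conformal flows which are not Riemannian.

\begin{example}\label{ex}
(a) The \emph{suspension} of a parabolic or loxodromic M\"obius transformation $f$ of $S^q$.

(b) Let $f=rA$ with $0<r<1$ and $A\in\mathrm{O}(q)$. The lines $\R\times\{X\}$ define the \emph{Hopf flow} of $f$ on the quotient of $(\R\times\R^q)\sm\{0\}$ by $(t,X)\mapsto(t/2,fX)$.
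\end{example}

By the theorem of Ferrand and Obata, the conformal group of a compact manifold other than the round sphere preserves a metric. Its expected analogue for foliations goes back to the work of Frances and Tarquini \cite{FT,Ta}, and is called the foliated Ferrand--Obata conjecture in \cite[\S1.3]{Ko}.

\begin{conjecture}\label{conj}
A conformal foliation of codimension $q\ge3$ on a compact manifold is Riemannian or transversely M\"obius.
\end{conjecture}

Tarquini \cite{Ta} proved this for transversely analytic foliations, and Kourganoff for transverse similarity structures. Complete conformal foliations are treated by Zhukova in \cite{Zh2}. The full statement also appears as a theorem in her paper \cite{Zh1}, whose methods are extended to rank one geometries in the note \cite{Zh3}. In \cite{Zh1} it complements the assertion that every non-Riemannian conformal foliation of codimension $q\ge3$, on a manifold which need not be compact, has an attracting minimal set. That assertion fails (Section \ref{noncompact}), and the later paper \cite{Ko} lists the conjecture as open. We use nothing from \cite{Zh1,Zh2,Zh3}.

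Our two main results are the following.

\begin{theorem}\label{A}
Conjecture \ref{conj} is true.
\end{theorem}

\begin{theorem}\label{B}
A conformal flow on a compact manifold of dimension at least $4$ is either Riemannian or isomorphic to one of the flows of Example \ref{ex}.
\end{theorem}

Theorem \ref{B} is the counterpart in all higher dimensions of the classification by Brunella and Ghys \cite{Br,Gh2} of transversely holomorphic flows on $3$-manifolds. Riemannian flows are described by the theory of Carri\`ere \cite{Car}. Flows with a transverse flat similarity structure were studied by Ghys in dimension $3$ \cite{Gh1}, and by Nishimori and Asuke \cite{Ni,As}. To our knowledge Theorem \ref{B} is new even for transversely M\"obius flows.

We prove both theorems for all regular Cartan geometries modelled on the boundary of a rank one symmetric space (Theorems \ref{main} and \ref{flows}). This is the class for which Frances \cite{Fr} extended the Ferrand--Obata theorem. It includes strictly pseudoconvex CR structures and quaternionic contact structures.

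Let us outline the proofs. As in \cite{FT,Fr}, the curvature vanishes wherever the holonomy contracts a fixed open set to a point. As in \cite{Ko}, we want to show that the absence of contraction propagates through the manifold. The difficulty is that the domain of a conformal holonomy map, unlike that of a similarity, is not controlled by derivatives along one leaf. We therefore follow a whole ball. If a very small ball ever reaches a definite size, then at the first such moment its image contains a ball of definite radius, and the inverse map contracts this ball. So a small ball without contracting points remains small under all holonomy maps. This forces a slightly larger ball to have the same property, and we can inflate it up to a uniform radius. To make sense of balls in a curved geometry we use the development of paths, following \cite{Fr}.

For flows, the main point is that every minimal set is a closed orbit. We first find a Lyapunov stable orbit near the minimal set. We then look at the times at which the transverse dilation along this orbit exceeds all its later values. Two such times which give nearby points have asymptotic futures. This produces a group of isometries of hyperbolic space, and a fixed point of one of its elements gives the closed orbit. The classification then follows from a connectedness argument.

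\section{The model spaces}

Let $\HH$ be a real, complex, quaternionic or octonionic hyperbolic space of real dimension $q+1\ge2$, with maximal sectional curvature $-1$. Let $G$ be an open subgroup of its isometry group and $S$ its sphere at infinity. Fix $o\in\HH$ and $\xi_0\in S$. Let $P$ be the stabilizer of $\xi_0$, and $P_o\subset P$ the compact subgroup fixing $o$. Then $S=G/P$ and $\HH=P/P_o$.

The geodesic from $o$ to $\xi_0$ determines a grading $\g=\g_{-2}\oplus\dots\oplus\g_2$, and transvections $\delta_r$, $r>0$, which act on $\g_j$ by $r^{-j}$ and commute with $P_o$. We have $P=P_o\{\delta_r\}N^+$, where $N^+=\exp(\g_1\oplus\g_2)$. The map $X\mapsto\exp(X)\xi_0$ identifies $\n:=\g_{-2}\oplus\g_{-1}$ with the complement of a point in $S$. In the conformal case $\n=\R^q$ and $\delta_rX=rX$.

The symbols $\ell$ and $\diam$ denote length and diameter for the round metric of $S$, viewed as the unit sphere of $T_o\HH$. We also use the visual distances $d_z$, $z\in\HH$, of Bourdon \cite{Bo}. They have diameter $1$, and satisfy $d_{gz}(g\xi,g\eta)=d_z(\xi,\eta)$ and
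\begin{equation}\label{vis}
d_z(\xi,\eta)^2=\Pi(z,\xi)\,\Pi(z,\eta)\,d_o(\xi,\eta)^2.
\end{equation}
Here $-\log\Pi(\cdot,\xi)$ is the Busemann function of $\xi$ vanishing at $o$, so it is $1$-Lipschitz. If $z$ lies on the ray from $o$ to $\xi_z$, the thinness of triangles gives
\begin{equation}\label{poi}
\Pi(z,\xi)\asymp\frac{u}{(u+d_o(\xi,\xi_z))^2},\qquad u:=e^{-\dist(o,z)},
\end{equation}
where $\asymp$ means that the ratio is bounded between positive constants. On bounded subsets of $\n$, the distance $d_o$ is bi-Lipschitz equivalent to the left-invariant Carnot--Carath\'eodory distance (see \cite{Pa}). In particular it dominates a multiple of the round distance.

The first lemma is classical.

\begin{lemma}\label{ns}
Let $g_i\to\infty$ in $G$. Along a subsequence, $g_i^{\pm1}o\to\xi^\pm\in S$, and $g_i$ tends to the constant map $\xi^+$ in the $C^1$ sense on compact subsets of $S\sm\{\xi^-\}$. If an open set $U$ contains $\xi^-$, then $g_iU$ eventually contains any given compact subset of $S\sm\{\xi^+\}$.

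In particular, for any open set $U$, the elements $g$ with $\diam gU\le1$ have uniformly bounded derivatives on each compact subset of $U$.
\end{lemma}

\begin{proof}
Write $g_i=k_i\delta_{r_i}k'_i$, where $k_i,k'_i$ fix $o$ and $r_i\to0$, and make $k_i,k'_i$ converge.
\end{proof}

Let $B_r\subset\n\subset S$ be the open Carnot--Carath\'eodory ball of radius $r$ about $\xi_0$, so that $B_r=\delta_rB_1$. Each $\eta\in B_r$ is joined to $\xi_0$ inside $B_r$ by the smooth path $\beta_\eta(t):=\delta_t\eta$, $t\in[0,1]$. We need two properties of the images of these balls.

\begin{lemma}\label{len}
There are $\e_0\in(0,1)$ and $C_0>0$ such that $\ell(g\beta_\eta)\le C_0\diam gB_r$ whenever $g\in G$, $\eta\in B_r$ and $\diam gB_r\le\e_0$.
\end{lemma}

\begin{proof}
Embed $S$ in a projective space by the Pl\"ucker coordinates of $gP\mapsto\Ad(g)\p$. Since $\n$ acts nilpotently, $g\beta_\eta$ is given by polynomials in $t$ of bounded degree. A path of small diameter lies in a fixed compact part of one of the standard affine charts. There its coordinates are rational functions of bounded degree, so they have a bounded number of intervals of monotonicity.
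\end{proof}

\begin{lemma}\label{fat}
For every $\e>0$ there is $c>0$ with the following properties, for all $r>0$, $z\in\HH$ and $g\in G$. If $B_r$ has $d_z$-diameter at least $\e$, it contains a $d_z$-ball of radius $c$. If $\diam gB_r\ge\e$, then $gB_r$ contains a round ball of radius $c$.
\end{lemma}

\begin{proof}
The round distance and $d_o$ are uniformly equivalent, so the second statement follows from the first with $z=g^{-1}o$. For the first we may take $r=1$. Below, $C$ denotes various constants depending only on $\e$. By \eqref{vis} and \eqref{poi},
\begin{equation}\label{dz}
d_z(\xi,\eta)\asymp\frac{u\,d_o(\xi,\eta)}{(u+d_o(\xi,\xi_z))(u+d_o(\eta,\xi_z))}.
\end{equation}
Choose $\xi,\eta\in B_1$ with $d_z(\xi,\eta)\ge\e/2$ and $d_o(\xi,\xi_z)\le d_o(\eta,\xi_z)$. Then $d_o(\xi,\eta)\le2d_o(\eta,\xi_z)$, so \eqref{dz} gives $d_o(\xi,\xi_z)\le Cu$.

Move $\xi$ a distance $u\le1$ towards $\xi_0$ along a minimizing Carnot--Carath\'eodory geodesic, stopping at $\xi_0$ if it is reached. The resulting point $\zeta$ satisfies $d_o(\zeta,\xi_z)\le Cu$, and $B_1$ contains the Carnot--Carath\'eodory ball of radius $u$ about $\zeta$. For $\eta'\notin B_1$ we thus have $d_o(\zeta,\eta')\ge u/C$, whence $u+d_o(\eta',\xi_z)\le Cd_o(\zeta,\eta')$. Now \eqref{dz} gives $d_z(\zeta,\eta')\ge1/C$.
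\end{proof}

\section{Foliations with a transverse geometry of rank one}

\subsection{The holonomy cocycle}
A Cartan geometry modelled on $S$ on a $q$-manifold $T$ is a principal $P$-bundle $\hat T\to T$ with a Cartan connection $\omega\in\Omega^1(\hat T,\g)$; see \cite{CS,Fr}. Its curvature is a function $\kappa:\hat T\to\Lambda^2(\g/\p)^*\otimes\g$ with $\kappa(\hat xp)=p^{-1}\kappa(\hat x)$. The geometry is \emph{regular} if $\kappa$ takes values in the $P$-submodule spanned by the components of homogeneity $j\ge1$. The element $\delta_r$ acts on such a component by $r^{-j}$. The geometry is \emph{flat} if $\kappa=0$, that is, if it is locally isomorphic to $S$. Conformal structures in dimension $q\ge3$ and strictly pseudoconvex CR structures determine canonical regular geometries.

Let $\F$ be a foliation of a compact manifold $M$. Cover $M$ by finitely many foliation charts $U_i$, with submersions $\pi_i:U_i\to T_i$ onto open balls, and let $\Hc$ be the holonomy pseudogroup on $T:=\bigsqcup T_i$. A \emph{transverse geometry of rank one} is a regular geometry on $T$ such that each $f\in\Hc$ lifts to a local automorphism $\hat f$ of $(\hat T,\omega)$. The lift is unique because $G$ acts effectively on $S$.

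Fix a section $s$ of $\hat T$ and a complete auxiliary metric on $T$, with balls $B(x,r)$. Define $p_f(x)\in P$ by
\[
\hat f(s(x))=s(f(x))\,p_f(x),\qquad\text{so that}\qquad p_{f\circ h}(x)=p_f(h(x))\,p_h(x).
\]
Put $\theta:=s^*\omega$. Modulo $\p$ this form is a coframe, in which $df_x$ is the differential of $p_f(x)$ at $\xi_0$.

\begin{definition}
A sequence $p_i\in P$ is \emph{contracting} if $\diam p_iV\to0$ for some neighborhood $V$ of $\xi_0$. A point $x\in T$ is \emph{contracting} if there are a neighborhood $U$ of $x$ and maps $f_i\in\Hc$, defined on $U$ and with values in a fixed compact set, such that $(p_{f_i}(y))_i$ is contracting for every $y\in U$. We denote the set of contracting points by $\Omega$.
\end{definition}

A contracting sequence remains so after multiplication on either side by bounded sequences of $P$. Hence $\Omega$ is open and $\Hc$-invariant. This section is devoted to the following precise form of Theorem \ref{A}.

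\begin{theorem}\label{main}
Let $\F$ be a foliation of a compact manifold with a transverse geometry of rank one. Then either $\Omega$ is empty and $\F$ is Riemannian, or $\Omega$ is dense, the geometry is flat and $\F$ is not Riemannian.
\end{theorem}

We begin with a known observation \cite{FT,Fr}.

\begin{lemma}\label{flat}
If $x\in\Omega$, then $\kappa$ vanishes over $x$, and $(df_i)_x\to0$ along a subsequence. In particular $\F$ is not Riemannian.
\end{lemma}

\begin{proof}
Write $p_i:=p_{f_i}(x)=m_i\delta_{r_i}n_i$ with $m_i\in P_o$ and $n_i\in N^+$. By Lemma \ref{ns}, along a subsequence $p_i^{-1}o=n_i^{-1}\delta_{r_i}^{-1}o$ tends to a point of $S\sm\{\xi_0\}$. In these horospherical coordinates, this means that $n_i$ converges and $r_i\to0$. Thus $(df_i)_x\to0$, and by regularity
\[
\kappa(s(x))=n_i^{-1}\delta_{r_i}^{-1}m_i^{-1}\kappa(s(f_i(x)))\longrightarrow0.\qedhere
\]
\end{proof}

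\subsection{Chains and developments}
Choose compact sets $A_i\subset U_i$ whose interiors cover $M$. Put $K:=\bigsqcup\pi_i(A_i)$, and let $K'$ be its closed $1$-neighborhood. Every orbit of $\Hc$ meets $\Int K$. Choose compact sets $A'_i\subset U_i$ containing $A_i$, with $K'=\bigsqcup\pi_i(A'_i)$. We call \emph{step} the germ of transition from $T_i$ to $T_j$ defined by a point of $A'_i\cap A'_j$.

By compactness, there are $r_*\in(0,1)$ and $L\ge2$ such that every step, with source $x$, has a representative $h\in\Hc$ with the following properties:
\begin{itemize}
\item $h$ is defined on $B(x,r_*)$ and maps this ball into $B(h(x),1)$;
\item $p_h(x)$ is $L$-Lipschitz on $S$;
\item the same holds for $h^{-1}$ at $h(x)$.
\end{itemize}
A \emph{chain} from $x$ is a sequence of compositions $f_k=h_k\circ\dots\circ h_1$, $0\le k\le n$, where $h_k$ is such a representative of a step with source $f_{k-1}(x)$. Subdividing leafwise paths shows that every germ of $\Hc$ with source and target in $K'$ is the germ of the last term of a chain whose intermediate points lie in $K$.

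Let $\alpha$ be a piecewise smooth path in $T$. Solve $\dot a=a\,\theta(\dot\alpha)$ in $G$ with $a(0)=1$. The path $\bar\alpha:=a\xi_0$ in $S$ is the \emph{development} of $\alpha$. We write $a_\alpha\in G$ for the endpoint of $a$. If $\alpha$ goes from $x$ to $y$ and $f\in\Hc$ is defined along $\alpha$, the identity $\hat f^*\omega=\omega$ gives
\begin{equation}\label{dev}
\overline{f\alpha}=p_f(x)\,\bar\alpha,\qquad p_f(y)=a_{f\alpha}^{-1}\,p_f(x)\,a_\alpha.
\end{equation}

Since $\theta$ is a coframe modulo $\p$, prescribing $\bar\alpha$ amounts to an ordinary differential equation for $(\alpha,a)$. As long as $(\alpha,a)$ remains in a compact set, its speed is comparable to that of $\bar\alpha$. We can therefore fix $\e_1>0$ and a compact set $\Nc=\Nc^{-1}\subset G$ with the following property: \emph{for $x\in K'$, every path from $\xi_0$ of length at most $\e_1$ is the development of a unique path $\alpha$ from $x$; this path has length less than $r_*$, and $a_\alpha\in\Nc$.}

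\begin{lemma}\label{ext}
Let $(f_k)_{k\le n}$ be a chain from $x$, and $\alpha$ a path from $x$. If $\ell(p_{f_k}(x)\bar\alpha)\le\e_1$ for all $k\le n$, then $f_n$ is defined along $\alpha$.
\end{lemma}

\begin{proof}
If $f_k$ is defined along $\alpha$, then $f_k\alpha$ has length less than $r_*$ by \eqref{dev}. So it lies in the domain of $h_{k+1}$.
\end{proof}

For the rest of this section, fix $\e>0$ with $L\e\le\e_0$ and $C_0L\e\le\e_1/2$. By Lemma \ref{len},
\begin{equation}\label{short}
\diam gB_r\le L\e,\quad\eta\in B_r\qquad\Longrightarrow\qquad\ell(g\beta_\eta)\le\e_1/2.
\end{equation}
For $x\in K$ and $\eta$ near $\xi_0$, let $\alpha_\eta$ be the path from $x$ with development $\beta_\eta$, and let $e_x(\eta)$ be its endpoint. The map $e_x$ depends smoothly on $x$. Linearizing the differential equation shows that its differential at $\xi_0$ is the inverse of the coframe. So for all small $r$ we have $\diam B_r\le\e$, and $e_x$ maps $B_r$ diffeomorphically onto a neighborhood of $x$ which contains a ball about $x$ of radius independent of $x\in K$. Only such $r$ are considered below.

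\subsection{Inflating a ball without contracting points}
For $x\in K$, set
\[
\Pc_x:=\{p_f(x)\mid f\in\Hc,\ f(x)\in K'\}.
\]
The next statement is the heart of the proof.

\begin{proposition}\label{key}
There is $r_0>0$ with the following property. If $x\in K$, $r\le r_0$ and $e_x(B_r)\cap\Omega=\emptyset$, then $\diam pB_r\le\e$ for all $p\in\Pc_x$.
\end{proposition}

\begin{proof}
Suppose that the conclusion fails for a pair $(x,r)$ with $e_x(B_r)\cap\Omega=\emptyset$. Take a chain from $x$ along which the diameter exceeds $\e$, and stop it the first time this happens. With $p_k:=p_{f_k}(x)$ we get
\[
\diam p_nB_r>\e,\qquad\diam p_kB_r\le L\e\quad(0\le k\le n).
\]
By Lemma \ref{fat}, $p_nB_r$ contains a round ball $\Delta$ of radius $c=c(\e)$, with center $p_n\eta$ for some $\eta\in B_r$. Let $\Delta'$ be the concentric ball of radius $c/2$. By \eqref{short} and Lemma \ref{ext}, $f:=f_n$ is defined along $\alpha_\eta$. The point $y:=f(e_x(\eta))$ is within distance $1$ of $K'$, and $y\notin\Omega$ by invariance.

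We claim that $f^{-1}$ is defined on $B(y,c')$, with $c'>0$ independent of $x$, $r$ and the chain. Let $\gamma$ be a path of length less than $c'$ from $y$ to a point $y'$. Let $\alpha'$ be $f\alpha_\eta$ followed by $\gamma$. Its development is $p_n\beta_\eta$ followed by a path $\gamma'$, whose length is at most a uniform multiple of $c'$. Each $p_kp_n^{-1}$ maps $\Delta$ into $p_kB_r$, which has diameter less than $1$. By Lemma \ref{ns}, its derivative on $\Delta'$ is bounded in terms of $c$ only. So for $c'$ small enough we have $\gamma'\subset\Delta'$ and $\ell(p_kp_n^{-1}\gamma')\le\e_1/2$. Together with \eqref{short}, this gives
\[
\ell(p_kp_n^{-1}\overline{\alpha'})\le\e_1\qquad(0\le k\le n).
\]
Lemma \ref{ext}, applied to the reversed chain, proves the claim. Moreover $f^{-1}(y')\in K'$, and \eqref{dev} gives
\begin{equation}\label{back}
p_{f^{-1}}(y')=a^{-1}p_n^{-1}a',\qquad a,a'\in\Nc,\quad a'\xi_0\in\Delta'.
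\end{equation}
There is a fixed neighborhood $V$ of $\xi_0$ which every such $a'$ maps into $\Delta$. As $p_n^{-1}\Delta\subset B_r$, the element \eqref{back} maps $V$ into $a^{-1}B_r$.

If the proposition were false, we would have such data with $r\to0$. Along a subsequence the points $y$ converge to some $y_\infty$, and $y_\infty\notin\Omega$ because $\Omega$ is open. But the maps $f^{-1}$, restricted to $B(y_\infty,c'/2)$, show that $y_\infty\in\Omega$.
\end{proof}

\begin{lemma}\label{grow}
Let $x\in K$ and $r<r_0$ satisfy $e_x(B_r)\cap\Omega=\emptyset$. Then every germ of $\Hc$ at $x$ with target in $K'$ extends to $e_x(B_r)$, with values within distance $1$ of $K'$. Moreover, for some $r'\in(r,r_0)$ the set
\[
\{p_f(y)\mid y\in e_x(B_{r'}),\ f\in\Hc,\ f(y)\in K\}
\]
is relatively compact in $P$. In particular $e_x(B_{r'})\cap\Omega=\emptyset$.
\end{lemma}

\begin{proof}
The first statement follows from Proposition \ref{key}, \eqref{short} and Lemma \ref{ext}. The extensions satisfy $p_f(e_x(\eta))\in\Nc\,p_f(x)\,a_{\alpha_\eta}$, and $a_{\alpha_\eta}\xi_0=\eta$.

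Suppose that a sequence $p_{f_i}(x)\in\Pc_x$ tends to infinity. By Proposition \ref{key} and Lemma \ref{ns}, a subsequence tends to a constant on compact subsets of $B_r$. Then $(p_{f_i}(e_x(\eta)))_i$ is contracting for every $\eta\in B_r$, so $x\in\Omega$, a contradiction. Hence $\Pc_x$ is relatively compact. For $r'>r$ close enough to $r$, we therefore have $\diam pB_{r'}\le2\e\le L\e$ for all $p\in\Pc_x$.

Let $y=e_x(\eta)$ with $\eta\in B_{r'}$. Consider a chain $(f_k)$ from $y$ with $f_k(y)\in K$ for $k\ge1$. We show by induction that $f_k$ is defined along $\alpha_\eta$ and that $f_k(x)\in K'$. If this holds for $k$, then $p_{f_k}(x)\in\Pc_x$, so $f_k\alpha_\eta$ has length less than $r_*$ by \eqref{short}. This path ends at $f_k(y)$. Hence $h_{k+1}$ is defined along it, and maps it into $B(f_{k+1}(y),1)\subset K'$. This completes the induction. By \eqref{dev}, $p_{f_k}(y)\in\Nc\Pc_x\Nc$, which is relatively compact.

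Finally, any compact subset of $T$ is covered by finitely many compact sets, each of which is mapped into $K$ by an element of $\Hc$. So $p_f(y)$ also stays bounded when $f(y)$ stays in an arbitrary compact set, and $y\notin\Omega$.
\end{proof}

The last ingredient is of the same type as Tarquini's results on equicontinuous foliations \cite{Ta2}. We give a direct proof.

\begin{lemma}\label{riem}
If $\Omega=\emptyset$, then $\F$ is Riemannian.
\end{lemma}

\begin{proof}
By Lemma \ref{grow} and compactness, $p_f(x)$ stays bounded when $x$ and $f(x)$ stay in compact sets. By the same lemma there is $r_1>0$ such that every germ with source $y\in K$ and target in $K$ extends to $B(y,r_1)$, with uniform bounds on its differential and on the inverse of its differential.

For $x\in T$, let $j(x)\in\HH$ be the circumcenter of the bounded set
\[
\{p_f(x)^{-1}o\mid f\in\Hc,\ f(x)\in\Int K\}.
\]
The map $j$ is locally bounded, and $j(f(x))=p_f(x)j(x)$ for all $f\in\Hc$. It is Borel, because countably many maps represent all germs of $\Hc$, and the circumcenter of a countable bounded set is the limit of the circumcenters of an exhausting sequence of finite subsets.

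We now smooth out $j$. Give $\n$ a $P_o$-invariant Euclidean norm. Choose $p\in P$ with $po=j(x)$. For small $X\in\n$, let $E_x(X)$ be the endpoint of the path from $x$ with development $p\beta_X$. Changing $p$ composes $E_x$ with a linear isometry of $\n$. Up to such isometries, \eqref{dev} gives $f\circ E_x=E_{f(x)}$ as long as $f$ is defined along these paths. In particular the differentials $(dE_x)_0$ define an $\Hc$-invariant measure $v$ on $T$, whose density is locally bounded between positive constants.

For small $\tau>0$, the maps $E_x$, $x\in K'$, belong to a $C^\infty$-compact family of embeddings of the ball $\{|X|\le\tau\}$. Let $\psi\ge0$ be a radial bump function supported in the interior of this ball, with $\psi(0)>0$. Set
\[
b_x:=(E_x)_*\big(\psi\,|dX|^2\big),\qquad b:=\int_{K'}b_x\,dv(x).
\]
Differentiation under the integral shows that $b$ is smooth, and it is positive definite on $\Int K$. Only the points $x$ at distance $O(\tau)$ from $y$ contribute to $b(y)$.

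Let $f$ be a germ from $y\in\Int K$ to $y'\in\Int K$, extended to $B(y,r_1)$. If $\tau$ is small enough, independently of $f$, then all points contributing at $y$ lie in $B(y,r_1/2)$, all points contributing at $y'$ lie in its image, and $f_*b_x=b_{f(x)}$ for $x$ in this ball. Changing variables gives $f^*b=b$ at $y$. Since $\Int K$ meets every orbit, $b|_{\Int K}$ extends to an invariant metric on $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $I$ be the interior of $T\sm\Omega$, and let $x\in I\cap K$. The set of $r\in(0,r_0]$ with $e_x(B_r)\cap\Omega=\emptyset$ is non-empty and contains its supremum. By Lemma \ref{grow}, this supremum is $r_0$. So $I$ contains a ball of uniform radius about each point of $I\cap K$.

Since $I$ is invariant and $\Int K$ meets every orbit, $I$ is closed. It thus defines an open and closed saturated subset of the connected manifold $M$. Hence either $\Omega=\emptyset$ or $\Omega$ is dense. Lemmas \ref{riem} and \ref{flat} finish the proof.
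\end{proof}

\section{Non-Riemannian flows}

Example \ref{ex} makes sense for every model $S$. Any $f\in G$ can be suspended. A loxodromic $f$ is conjugate to $m\delta_r$ with $m\in P_o$ and $r<1$. This is a linear contraction of $\n\cong\R^q$, so it has a Hopf flow. For non-elliptic $f$ these flows have contracting points, so they are not Riemannian. Theorem \ref{B} is a special case of the following converse.

\begin{theorem}\label{flows}
Let $\F$ be a non-Riemannian flow of codimension $q\ge3$ on a compact manifold $M$, with a transverse geometry of rank one. Up to a diffeomorphism preserving the flow and its transverse geometry, $\F$ is the suspension of a parabolic or loxodromic element of $G$, or the Hopf flow of a loxodromic element of $G$.
\end{theorem}

We assume the hypotheses of this theorem throughout the section.

\subsection{Stable orbits}
By Theorem \ref{main} the geometry is flat. So there are a homomorphism $\rho$ from $\Gamma:=\pi_1(M)$ to $G$ and a $\rho$-equivariant submersion $D:\tilde M\to S$. The components of the fibers of $D$ are the lifted orbits. Choose a metric on $M$, and let $x_t$ be the image of $x\in\tilde M$ at time $t$ under the unit speed flow. Since $\HH$ is contractible, there is a smooth $\rho$-equivariant map $O:\tilde M\to\HH$. Put
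\[
d_x:=d_{O(x)},\qquad\lambda_x(t):=\frac{\Pi(O(x_t),Dx)}{\Pi(O(x),Dx)}.
\]
The function $\lambda$ is a continuous $\Gamma$-invariant multiplicative cocycle. It measures the transverse dilation along orbits.

Exponentiating the normal spaces to the orbits gives a smooth equivariant family of local sections $\sigma_x$ of $D$, with $\sigma_x(Dx)=x$. Given a small $\e>0$, we say that $\eta\in S$ \emph{accompanies} $x$ during an interval of time if $d_{x_t}(\eta,Dx)\le\e$ on this interval. By compactness of $M$ we can fix $C_1>0$, and then $\e<1/4$, such that the following hold.
\begin{itemize}
\item[(S1)] If $\eta$ accompanies $x$ during an interval containing $0$, and $y:=\sigma_x(\eta)$, then $\sigma_{x_t}(\eta)=y_{\chi(t)}$ on this interval, with $\chi(0)=0$ and $\frac12\le\chi'\le2$. Moreover
\[
\dist(x_t,y_{\chi(t)})\le C_1d_{x_t}(\eta,Dx),\qquad\dist(O(x_t),O(y_{\chi(t)}))\le1.
\]
\item[(S2)] Two points of a fiber of $D$ at distance at most $4C_1\e$ lie on the same orbit.
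\end{itemize}

We call the orbits of $x$ and $y$ \emph{asymptotic} if $\dist(x_t,y_{\chi(t)})\to0$ as $t\to+\infty$, for some increasing homeomorphism $\chi$ between neighborhoods of $+\infty$. This is a $\Gamma$-invariant equivalence relation. By (S1) and (S2):
\begin{itemize}
\item[(S3)] If $d_{x_t}(\eta,Dx)\to0$, then exactly one orbit in $D^{-1}(\eta)$ is asymptotic to that of $x$.
\end{itemize}

\begin{lemma}\label{unb}
The image under $O$ of a half-orbit is never bounded.
\end{lemma}

\begin{proof}
Otherwise, taking a limit of translates of this half-orbit by $\Gamma$, we find $y$ whose full orbit has bounded image. By \eqref{vis}, all points near $Dy$ accompany $y$ for all $t\in\R$. So the orbit of every $z$ near $y$ has bounded image.

Read through $D$, the holonomy germs along the orbit of $z$ with target in a given compact subset of $T$ are elements $\rho(a)$, where $az_t$ lies in a fixed compact subset of $\tilde M$. These elements are bounded in $G$, because $\rho(a)O(z_t)=O(az_t)$. By Lemma \ref{flat}, no such $z$ corresponds to a contracting point. This contradicts the density of $\Omega$.
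\end{proof}

\begin{definition}
A point $x\in\tilde M$ is \emph{stable} if $Dx$ is not in the closure of $\{O(x_t)\mid t\ge0\}$ in $\HH\cup S$.
\end{definition}

This property is invariant under $\Gamma$ and under the flow. If $x$ is stable, \eqref{poi} gives
\begin{equation}\label{st}
\Pi(O(x_t),\eta)\asymp e^{-\dist(o,O(x_t))}\qquad\text{for $t\ge0$ and $\eta$ near $Dx$.}
\end{equation}
Hence $d_{x_t}(\eta,Dx)\le Cd_o(\eta,Dx)$, and (S1) has two consequences. First, $x$ is Lyapunov stable: the forward orbit of a point close enough to $x$ stays arbitrarily close to that of $x$, after reparametrization. Second, the stable points form an open set, on which $\sup_{t\ge0}\lambda_y(t)$ is locally bounded.

\begin{lemma}\label{zero}
If $x$ is stable, then $\lambda_x(t)\to0$ as $t\to+\infty$.
\end{lemma}

\begin{proof}
By \eqref{st} and Lemma \ref{unb}, $\liminf\lambda_x(t)=0$. Suppose that $\limsup\lambda_x(t)>0$. Then $O(x_{t_i})$ is bounded for some sequence $t_i\to\infty$. Along a subsequence, there are $a_i\in\Gamma$ with $a_ix_{t_i}\to y$ and $\rho(a_i)\to g\in G$. We have $Dy=gDx$, and $O(y_t)$ lies in the closure of $g\{O(x_s)\mid s\ge0\}$ for all $t$. So $y$ is stable.

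We now work in $M$, with the same notation. Let $Y$ be the $\omega$-limit set of $x$. Let $V$ be an open neighborhood of $y\in Y$ whose closure consists of stable points. The forward orbit of $x$ comes arbitrarily close to each $z\in Y\cap\overline V$. By Lyapunov stability, the forward orbit of $z$ then accumulates on $y$, so it enters $V$ at some time $t\ge1$.

By compactness there is $t_*$ such that every point near $Y\cap\overline V$ enters $V$ at a time in $[1,t_*]$. All late visits of the orbit of $x$ to $V$ are near $Y\cap\overline V$. So this orbit visits $V$ with bounded gaps. Since $\sup_{t\ge0}\lambda_z(t)$ is bounded on $\overline V$, we get $\lambda_x(t)\le C\lambda_x(s)$ for all large $s$ and all $t\ge s$. As $\liminf\lambda_x=0$, this forces $\lambda_x(t)\to0$, a contradiction.
\end{proof}

\begin{proposition}\label{close}
The orbit of a stable point is asymptotic to a lift of a closed orbit.
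\end{proposition}

\begin{proof}
Let $x$ be stable. By Lemma \ref{zero}, there are times $t_i\to\infty$ with $\lambda_x(t)\le\lambda_x(t_i)$ for all $t\ge t_i$. Along a subsequence, choose $a_i\in\Gamma$ such that $z^i:=a_ix_{t_i}$ converges to a point $z$. Then $\lambda_{z^i}\le1$ and $\lambda_z\le1$ on $[0,\infty)$.

Put $\eta_i:=Dz^i=\rho(a_i)Dx$ and $y^i:=\sigma_z(\eta_i)$. The point $y^i$ is obtained from $z^i$ by flowing for a time which tends to $0$. So for large $i$ we have $\lambda_{y^i}\le2$ on $[0,\infty)$, and $\lambda_{y^i}(t)\to0$ as $t\to\infty$. As long as $\eta_i$ accompanies $z$, \eqref{vis} and (S1) give
\[
d_{z_t}(\eta_i,Dz)^2=d_z(\eta_i,Dz)^2\,\lambda_z(t)\,\frac{\Pi(O(z_t),\eta_i)}{\Pi(O(z),\eta_i)}\le e^2\,d_z(\eta_i,Dz)^2\,\lambda_{y^i}(\chi(t)).
\]
For large $i$ the right hand side is less than $\e^2/2$. Hence $\eta_i$ accompanies $z$ for all $t\ge0$, and $d_{z_t}(\eta_i,Dz)\to0$. So the orbit of $a_ix$ is asymptotic to that of $z$.

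Discard finitely many terms, and replace $x$ by $a_1x$ and $a_i$ by $a_ia_1^{-1}$. Then $z$ is asymptotic to $x$, and all the $a_i$ belong to the subgroup
\[
A:=\{a\in\Gamma\mid ax\text{ is asymptotic to }x\}.
\]
It is enough to find $b\in A\sm\{1\}$ and a fixed point $\eta$ of $\rho(b)$ with $d_{x_t}(\eta,Dx)\to0$. Indeed, the orbit given by (S3) is then $b$-invariant by uniqueness. Since $b$ acts freely, this orbit projects to a closed orbit.

The points $\rho(a_i)^{-1}O(z^i)=O(x_{t_i})$ leave every compact set of $\HH$, by \eqref{st} and Lemma \ref{zero}, and they do not accumulate at $Dx$. By Lemma \ref{ns}, $\rho(a_i)o$ therefore has the same limit as $\rho(a_i)Dx$, namely $Dz$. So $Dz$ lies in the limit set of $\rho(A)$, and $A\ne\{1\}$. If it is the only limit point, it is fixed by $\rho(A)$, and we take $\eta=Dz$.

Otherwise $\rho(A)$ has at least two limit points, so it contains a loxodromic element $\rho(b)$ \cite[\S8]{Gr}. Write $\dist(bx_t,x_{\chi(t)})\to0$. The displacement of $b$ is bounded below, so $|\chi(t)-t|\ge c>0$ for large $t$. Replacing $b$ by $b^{-1}$ if necessary, we have $\chi(t)\ge t+c$. Let $\eta$ be the repelling fixed point of $\rho(b)$, and $l>0$ its translation length. Then $\Pi(\rho(b)w,\eta)=e^{-l}\Pi(w,\eta)$ for all $w\in\HH$. Hence, for some $t_0$,
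\[
\Pi(O(x_{\chi(t)}),\eta)\le\Pi(O(x_t),\eta)\qquad\text{for all }t\ge t_0.
\]
The iterates of $[t_0,\chi(t_0)]$ under $\chi$ cover $[t_0,\infty)$, so $\Pi(O(x_t),\eta)$ is bounded for $t\ge0$. By \eqref{vis} and Lemma \ref{zero}, $d_{x_t}(\eta,Dx)\to0$.
\end{proof}

\begin{proposition}\label{minimal}
Every minimal set $Z\subset M$ is a closed orbit.
\end{proposition}

\begin{proof}
Take $x\in\tilde M$ over $Z$. Composing $D$ and $O$ with an element of $G$, we may assume $Dx=\xi_0$. For each $n$, choose $r$ by continuity so that the maximum over $t\in[0,2n]$ of the $d_{x_t}$-diameter of $B_r$ equals $\e$. Let it be attained at $t_n$. All points of $B_r$ accompany $x$ during $[0,2n]$. By Lemma \ref{fat}, $B_r$ contains a $d_{x_{t_n}}$-ball of radius independent of $n$.

One of the intervals $[t_n,t_n+n]$ and $[t_n-n,t_n]$ lies in $[0,2n]$. Translate $x_{t_n}$ into a compact set by $\Gamma$, pass to a limit, and reverse the flow if necessary. We obtain a point $w$ over $Z$ and a non-empty open set $U\subset S$ whose points accompany $w$ for all $t\ge0$.

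The $d_{w_t}$-diameter of $U$ is at most $2\e<1$. By Lemma \ref{ns}, $O(w_t)$ does not accumulate at any point of $U$ as $t\to+\infty$. So for $\zeta\in U$ the point $y:=\sigma_w(\zeta)$ is stable. By Proposition \ref{close}, it is asymptotic to a point $v$ with $bv=v_\tau$, for some $b\in\Gamma$ and $\tau>0$. By Lemma \ref{unb}, $\rho(b)$ is not elliptic, so $O(v_t)$ tends to a fixed point $\xi\in S$ of $\rho(b)$. For a suitable reparametrization $\chi$ and large $t$, we have $\dist(w_t,v_{\chi(t)})\le2C_1\e$. In particular $O(w_t)\to\xi$, and $\xi\ne\zeta$.

If $Dw\ne\xi$, then $d_{w_t}(\zeta,Dw)\to0$ by \eqref{vis} and \eqref{poi}. So $w$ is asymptotic to $y$, hence to $v$, and $Z$ contains a closed orbit.

If $Dw=\xi$, take $t$ large and $t'$ with $\chi(t')=\chi(t)+\tau$. The points $bw_t$ and $w_{t'}$ lie in $D^{-1}(\xi)$, at distance at most $4C_1\e$. By (S2) the orbit of $w$ is $b$-invariant, and again $Z$ contains a closed orbit. By minimality, $Z$ equals this orbit.
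\end{proof}

\subsection{The basins of the closed orbits}
Let $C$ be a closed orbit of period $\tau$, let $v$ be a point over it, and define $b_C\in\Gamma$ by $b_Cv=v_\tau$. Through $D$, the first return map of $C$ is the germ of $f:=\rho(b_C)^{-1}$ at $\xi:=Dv$. By Lemma \ref{unb}, $f$ is loxodromic or parabolic. Accordingly we call $C$ attracting, repelling or parabolic. The group $\langle f\rangle$ acts freely and properly on $S_f:=S\sm\mathrm{Fix}(f)$.

Identify a small transversal to $C$ with an open ball $N\subset S$ about $\xi$. We take it so small that $\overline N$ contains no other fixed point of $f$, and that $f\eta$ is the first return of $\eta$ to $N$ whenever both points lie in $N$. Set
\[
N^\pm:=\{\eta\in N\sm\{\xi\}\mid f^{\pm k}\eta\in N\text{ for all }k\ge0\},
\]
and let $W^\pm(C)\subset M$ be the union of the orbits through $N^\pm$.

The set $N^+$ is empty exactly when $C$ is repelling. Otherwise $f^k\to\xi$ uniformly on compact subsets of $S_f$. In that case $N^+$ is open, the orbits in $W^+(C)$ converge to $C$ as $t\to+\infty$, and they correspond bijectively to the points of $S_f/\langle f\rangle$. Symmetric statements hold for $N^-$.

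\begin{lemma}\label{basin}
The set $C\cup W^+(C)\cup W^-(C)$ is open. Every orbit other than $C$ which accumulates on $C$ as $t\to\pm\infty$ lies in $W^\pm(C)$.
\end{lemma}

\begin{proof}
For the first statement we show that $N^+\cup N^-$ contains a punctured neighborhood of $\xi$. This is clear if $f$ is loxodromic. If $f$ is parabolic, $Q:=S\sm N$ is compact in $S_f$. So there is $k_0$ with $f^kQ\cap Q=\emptyset$ for $k>k_0$. If $f^{-i}\eta$ and $f^j\eta$ lie in $Q$, with $i,j\ge0$, then $i\le k_0$. Thus $\eta$ belongs to $\bigcup_{0\le i\le k_0}f^iQ$, a compact set which does not contain $\xi$.

Now suppose that an orbit other than $C$ accumulates on $C$ as $t\to+\infty$ and misses $N^+$. Then it meets $N^-$ at arbitrarily late times, at points $\eta_1,\eta_2,\dots$. The visits to $N$ before $\eta_i$ are exactly the points $f^{-k}\eta_i$. Hence $f^k\eta_1\in N$ for all $k\ge0$, that is, $\eta_1\in N^+$, a contradiction. The case $t\to-\infty$ is symmetric.
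\end{proof}

\begin{proof}[Proof of Theorem \ref{flows}]
By Proposition \ref{minimal}, every half-orbit accumulates on a closed orbit. So the open sets of Lemma \ref{basin} cover $M$. Each of them contains a single closed orbit, so there are finitely many closed orbits.

Their complement $M_0$ is connected. It is the disjoint union of the open sets $W^+(C)$, and also of the open sets $W^-(C)$. Hence
\[
M_0=W^+(C_+)=W^-(C_-)
\]
for some closed orbits $C_\pm$, and there is no other closed orbit. Either $C_+=C_-$ is parabolic, or $C_+$ is attracting and $C_-$ is repelling.

Put $b:=b_{C_+}$ and $f:=\rho(b)^{-1}$. The flow makes $M_0$ a principal $\R$-bundle over $\Sigma:=S_f/\langle f\rangle$. Since $q\ge3$, $S_f$ is simply connected and $\pi_1(M_0)=\pi_1(M)$. So $\Gamma$ is infinite cyclic. A generator is represented by an orbit segment from $\eta$ to $f\eta$, closed up by a path in $N^+$. Such a loop can be taken arbitrarily close to $C_+$, so $\Gamma=\langle b\rangle$. By symmetry $b_{C_-}=b^{\pm1}$, and the preimage $\tilde C_\pm$ of $C_\pm$ in $\tilde M$ is a single orbit.

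Let $\tilde N^+$ be the lift of $N^+$ at the chosen point of $\tilde C_+$. Every orbit over $M_0$ meets $b^k\tilde N^+$ for all large $k$. The map $D$ sends this set bijectively onto $f^{-k}N^+$, and these images increase to $S_f$. So $D$ induces a bijection from the set of orbits over $M_0$ to $S_f$.

\emph{Case 1: $b_{C_-}=b$.} This includes the parabolic case. In the loxodromic case, $D\tilde C_+$ and $D\tilde C_-$ are the attracting and the repelling fixed points of $f$. In both situations every fiber of $D$ is exactly one orbit. Hence $\tilde M\cong S\times\R$ with the flow acting by translations, and $b^{-1}(\eta,t)=(f\eta,t-\tau(\eta))$ for some smooth function $\tau$.

By proper discontinuity, $\tau_n:=\sum_{0\le k<n}\tau\circ f^k$ has no zero for large $n$. It is positive at $D\tilde C_+$, hence everywhere. The function $\tau$ is cohomologous to $\tau_n/n$, so after changing the trivialization we have $\tau>0$. Then $S\times\{0\}$ projects to a global cross-section with return map $f$, and $\F$ is the suspension of $f$.

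\emph{Case 2: $b_{C_-}=b^{-1}$.} Now $f$ is loxodromic, and $D\tilde C_-$ is the repelling fixed point of $f^{-1}$, so $D\tilde C_-=D\tilde C_+$. After a conjugation this point is $\xi_0$ and $f=m\delta_r$ with $r<1$.

The Hopf flow of $f$ also has two closed orbits over $\xi_0$, with return maps $f$ and $f^{-1}$, and their complement is a principal $\R$-bundle over $\Sigma$. The germ of a flow along a closed orbit is determined by the return map. So there are isomorphisms $\Phi_\pm$ from neighborhoods of these two orbits onto neighborhoods of $C_\pm$, compatible with the developing maps.

Trivialize both bundles over the compact manifold $\Sigma$. For $\pm t$ large we have $\Phi_\pm(\eta,t)=(\eta,\phi_\pm(\eta,t))$, where $\partial_t\phi_\pm>0$ and $\phi_\pm\to\pm\infty$ uniformly as $t\to\pm\infty$. Choose a smooth function $\phi$ on $\Sigma\times\R$ with $\partial_t\phi>0$ which equals $\phi_\pm$ near $t=\pm\infty$. Then $(\eta,t)\mapsto(\eta,\phi(\eta,t))$ extends by $\Phi_\pm$ to an isomorphism from the Hopf flow of $f$ to $\F$.
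\end{proof}

\section{Examples and applications}

\subsection{Topology and holonomy}
In this subsection $M$ is compact.

\begin{corollary}
Let $\F$ be a conformal or transversely strictly pseudoconvex CR flow on $M$, of codimension $q\ge3$. Unless $M$ is an $S^q$-bundle over the circle, $\F$ is Riemannian. In all cases every minimal set of $\F$ is a torus, and $M$ is a torus if some orbit is dense.
\end{corollary}

\begin{proof}
The flows of Theorem \ref{flows} live on sphere bundles over the circle, their minimal sets are circles, and they have no dense orbit. The orbit closures of a Riemannian flow on a compact manifold are tori \cite{Car}.
\end{proof}

Part (ii) of the next corollary is the analogue of Brunella's global stability theorem in complex codimension one \cite{Br2}.

\begin{corollary}
Let $\F$ be a foliation of $M$ with a transverse geometry of rank one.
\begin{itemize}
\item[(i)] If every homomorphism $\pi_1(M)\to G$ has bounded image, for instance if $\pi_1(M)$ is finite, then $\F$ is Riemannian.
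\item[(ii)] If one leaf is compact with finite holonomy, then so are all leaves.
\end{itemize}
\end{corollary}

\begin{proof}
(i) By Theorem \ref{main} we may assume that the geometry is flat. The bounded group $\rho(\pi_1(M))$ preserves a metric on $S$, which we pull back by the developing map.

(ii) By Reeb's local stability theorem, such leaves form an open set. It contains no contracting point, so $\Omega=\emptyset$ and $\F$ is Riemannian. Let $x\in K$ be a limit of points of this open set, and let $y$ be such a point close to $x$. By Lemma \ref{grow}, the germs at $x$ with target in $K$ extend to local isometries of a fixed connected neighborhood containing $y$, with values in a compact set. They are determined by their germs at $y$, so they are finite in number. Hence the leaf of $x$ is compact with finite holonomy, and the open set is also closed.
\end{proof}

We finally return to Weyl connections. For closed connections, the first assertion below is the theorem of Kourganoff from which the main result of \cite{BM} is deduced in \cite{Ko}.

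\begin{corollary}
Let $\F$ be a non-Riemannian conformal foliation of $M$, of codimension $q\ge2$, with a holonomy-invariant transverse Weyl connection $\nabla$. Then $\nabla$ is flat. If $\F$ is a flow and $q\ge3$, it is a Hopf flow.
\end{corollary}

\begin{proof}
Theorem \ref{main} applies. For $q=2$ this is because $\nabla$ determines a M\"obius structure \cite{Cal}. At a contracting point, the curvature of $\nabla$ satisfies $|R|(x)=\|(df_i)_x\|^2\,|R|(f_i(x))\to0$, for any metric in the conformal class. So $R=0$ by density. The simply connected compact manifold $S^q$ has no flat torsion-free connection, which rules out suspensions in Theorem \ref{B}.
\end{proof}

\subsection{A non-compact example}\label{noncompact}
Let $B$ be the open unit ball of $\R^q$, $q\ge3$. Choose homotheties $h_n:B\to B$, $n\ge1$, whose images have pairwise disjoint closures in $B\sm\{0\}$ and converge to $\{0\}$. Put $I_n:=(n,n+\frac12)$, and consider the following open subsets of $B\times\R^2$:
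\begin{align*}
M_1&:=\big(B\times\R\times(-\infty,0)\big)\cup\bigcup_n\big(B\times I_n\times(-\infty,1)\big),\\
M_2&:=\big(B\times\R\times(1,\infty)\big)\cup\bigcup_n\big(h_n(B)\times I_n\times(0,\infty)\big).
\end{align*}
Glue $(y,s,t)\in M_1$ to $(h_n(y),s,t)\in M_2$ for $s\in I_n$ and $0<t<1$. The result is a connected Hausdorff manifold, with a conformal foliation given by $y=\mathrm{const}$. Its pseudogroup is generated by the maps $h_n$ from a first copy of $B$ to a second one.

All leaves have trivial holonomy. The foliation is not Riemannian, since the $h_n$ shrink $B$ to a point. Its minimal sets are the closed leaves, which correspond to the points of $B\sm\bigcup h_n(B)$ in the second copy. Each of them is a limit of other closed leaves. So no minimal set is an attractor, that is, lies in the closure of every nearby leaf.

Moreover, the conformal structure can be changed arbitrarily on a ball of the second copy disjoint from all the $h_n(B)$. This gives a conformal foliation which is neither Riemannian nor transversely M\"obius. Compactness is therefore essential in Theorem \ref{A}.

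\subsection{Open problems}
Our results leave two questions unanswered for leaves of dimension at least $2$.
\begin{enumerate}
\item For a non-Riemannian flow of codimension $q\ge3$, the non-contracting points form at most one closed orbit. For a general non-Riemannian foliation of a compact manifold, we only know that they are nowhere dense. Do they always form a finite union of compact leaves? In particular, we do not prove the statement of \cite{Zh1} on attractors in the compact case, except for flows.
\item Which subgroups of $G$ are holonomy groups of non-Riemannian foliations of compact manifolds whose developing map is not a fibration onto its image? For flows of codimension $q\ge3$, Theorem \ref{flows} shows that they are the cyclic loxodromic groups.
\end{enumerate}

\end{document}
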